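\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}

\begin{document}

\title{Almost Every Isentrope is Locally Connected\\ in the Spaces of Real Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I consider the polynomial maps of the interval of a fixed degree $d\geq 3$ whose critical points are all real. The level-sets of the topological entropy in their parameter space are connected, but some of them are not locally connected. I show that this pathology is confined to a set of entropy values of Hausdorff dimension zero. For all other values, in every degree, the level-set is locally connected and arcwise connected; for cubic maps it is a simple arc. The proof follows curves in parameter space along which only one critical point is free. A quasiconformal construction shows that a definite change in the combinatorics of that point costs only a small displacement, uniformly through parabolic bifurcations.
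\end{abstract}

\tableofcontents

\section{Previous work and summary of results}

This paper is about the shape of the sets on which the topological entropy $h$ of a polynomial interval map is constant. These sets are called isentropes. In the logistic family the entropy is monotone, so each isentrope is a point or an interval (\cite{MTh}). For families with more parameters, Milnor proposed to express monotonicity as connectedness of the isentropes. This was proved for cubic maps by Milnor and Tresser (\cite{MTr}) and for compositions of two logistic maps by Radulescu (\cite{R}). Bruin and van Strien (\cite{BvS}) proved it for polynomials of any degree with real critical points, and Kozlovski (\cite{K}) found a shorter argument.

Connectedness says little about how one can move within an isentrope. In degree at least five, infinitely many isentropes are not locally connected (\cite{BvS2}). Bruin and van Strien ask for which entropies this happens, and they point out in \cite{BvS} that it was not known whether \emph{any} isentrope is locally connected. I am not aware of an earlier example with $d\geq 3$ and $0<h<\log d$. The present paper proves:

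\medskip
\noindent\textbf{Main Theorem.} \emph{For each $d\geq 3$ there is a set $\E\subset[0,\log d]$ of Hausdorff dimension zero with the following property. For every $h_0\in[0,\log d]\setminus\E$, the $h_0$-isentrope in the space of boundary anchored polynomials of degree $d$ and given shape, with distinct real critical points, is locally connected and arcwise connected. It is the common boundary of $\{h<h_0\}$ and $\{h>h_0\}$. If $d=3$, it is a simple arc.}
\medskip

The cubic statement settles, for almost every entropy, the question of contractibility left open in \cite{MTr}. I do not prove contractibility in higher degrees, and I do not know whether $\E$ can be replaced by a countable set.

The main obstacle comes from parabolic cycles which attract several critical points. The relative position of these points is a parameter that the kneading-data does not see, and it is the source of the examples in \cite{BvS2}. Near such a map, a tiny change of kneading-data could require a long trip in parameter space, and the rigidity theorems do not rule this out. The argument runs as follows.

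I first show that if $h(f)\notin\E$, then $f$ has a \emph{conical} critical point $c$: one whose small neighborhoods are carried to a fixed size with no further folding. This is a counting argument in the model of constant slope. It applies to every map of the isentrope at once.

I then surround $c$ by a small puzzle piece $V$. For all maps near $f$, the set of points that ever visit $V$ has small area.

Starting from a hyperbolic map near $f$, I freeze all critical points except $c$. This defines a curve, which I call a bone by analogy with \cite{MTr} and \cite{R}. As in those papers, a uniqueness statement of Thurston's type governs the entropy along it. Following finitely many bones, one changes the combinatorics of $c$ by a definite amount, while the entropy stays on a prescribed side of its initial value.

The two ends of this path are related by a map of bounded dilatation which is conformal at the points that never visit $V$. So the path is confined to a small ball, whatever the other critical orbits do. In the last section I deduce that the complement of the isentrope has no long thin fingers, and local connectivity follows.

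\section{Combinatorics}

\subsection{The parameter space}

Let $I=[-1,1]$. Let $P$ be the space of real polynomials $f$ of degree $d$, with $f(I)\subset I$ and $f(\partial I)\subset\partial I$, of a fixed shape (increasing or decreasing at $-1$), and with $d-1$ distinct critical points in the interior of $I$. I keep the same letter for a critical point as the map varies. The isentropes are
$$i(h_0)=\{f\in P:\ h(f)=h_0\}.$$
We will use the following known facts.

\begin{itemize}
\item[(F1)] The critical values are analytic coordinates on $P$. They identify it with the convex set of strictly alternating vectors in $I^{d-1}$ (\cite{dMvS}, \cite{MTr}). Balls are taken in these coordinates and intersected with $P$. The entropy depends continuously on the polynomial, also when critical points collide (\cite{MTh}, \cite{MTr}).
\item[(F2)] Hyperbolic maps are dense in $P$ (\cite{KSvS}).
\item[(F3)] The isentropes are connected (\cite{BvS}).
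\item[(F4)] $h(f)=\limsup\frac1k\log^+ Neg(f^k)$, where $Neg(f^k)$ counts the fixed points of $f^k$ at which its derivative is negative (\cite{MTr}).
\end{itemize}

Call a map \emph{generic} if it is hyperbolic and its critical orbits are infinite and pairwise disjoint. Each critical relation defines a proper analytic subset of $P$, so generic maps are dense by (F2).

\subsection{A discussion on the constant slope model}

Suppose $h(f)=\log s>0$. By \cite{MTh} there are a monotone continuous surjection $\pi:I\to[0,1]$ and a map $T$ with slopes $\pm s$ such that $\pi\circ f=T\circ\pi$. Let $C$ consist of $0$, $1$ and the $\pi$-images of the critical points. Call $x\in I$ \emph{good} if the $T$-orbit of $\pi(x)$ is finite and avoids $C$. By a \emph{repeller} I mean a compact, forward invariant, uniformly expanding subset of the interior of $I$. A repeller contains no critical point, and it moves holomorphically under small perturbations of the map.

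\begin{lemma}\label{good}
(a) The $\pi$-images of the good points are dense.

(b) A good point is alone in its $\pi$-fiber, and it eventually maps to a repelling cycle.

(c) Let $A$ be a finite forward invariant set of good points. There are a repeller $\Lambda$ and a finite forward invariant set $A'$ of good points, with $A\subset A'\subset\Lambda$, such that every point of $\Lambda$ eventually maps into $A'$, and $\Lambda$ approaches each point of $A$ from both sides along sequences with bounded ratios of consecutive distances.
\end{lemma}

\begin{proof}
(a) The closure of the $T$-orbit of an interval is a finite union of intervals on which $T$ has entropy $\log s$. So the interval contains preimages of infinitely many cycles. Only finitely many cycles can be reached from $C$.

(b) The immediate basin of a non-repelling cycle contains a critical point, and $\pi$ is constant on each interval of this basin. So the periodic fiber of a good point contains no non-repelling periodic point. As an iterate of $f$ maps this fiber monotonically into itself, it is a single repelling point. The preperiodic fibers map injectively into it.

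(c) By (a) and (b), good points accumulate on every good point from both sides. For each cycle in $A$, choose two good points very close to one of its points, one on each side. Let $A'$ be the union of $A$ and their forward orbits. To get $\Lambda$, add all their pullbacks by the local inverse branches along $A$.
\end{proof}

\begin{defn}
An eventually periodic point is \emph{two-sided} if it lies in a repeller which accumulates on it from both sides. A critical point is \emph{pinned} if it eventually maps to a two-sided point. We write $\sigma(f)$ for the number of pinned critical points of $f$.
\end{defn}

By lemma \ref{good}, good points are two-sided, and so are their continuations to nearby maps.

\begin{defn}
A critical point $c$ with infinite orbit is \emph{conical} if there are an open interval $J$, good points $p<p'$ in $J$, and infinitely many $n$ such that $f^n(c)\in(p,p')$ and $f^{n-1}$ maps an interval around $f(c)$ diffeomorphically onto $J$.
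\end{defn}

\subsection{The exceptional entropies}

Let $\E$ consist of $0$ and the entropies of all maps in $P$ which have positive entropy and no conical critical point.

\begin{thm}\label{dim}
$\E$ has Hausdorff dimension zero.
\end{thm}

\begin{proof}
Let $f$ be such a map. Consider the one-sided itineraries of the points of $C$, for the partition of $[0,1]$ by $C$. There are at most $2d$ of them; call them the \emph{basic sequences}. We claim that each one is either eventually periodic or, after a nonempty prefix, a concatenation of initial blocks of basic sequences whose lengths tend to infinity.

A point of $C$ with finite orbit gives the first alternative. If the orbit is infinite, let $\pi(c)$ be its last point in $C$. Put $x=T(\pi(c))$ and
$$\delta_j=\operatorname{dist}(T^jx,C)>0,\qquad r_n=\min_{0\le j<n}s^{n-j}\delta_j .$$
The map $T^n$ carries an open interval around $x$, without meeting $C$ on the way, onto the interval of radius $r_n$ around $T^nx$. Suppose that $r_n\geq 2r>0$ and $T^nx\to z$ along a subsequence. Then $c$ is conical: take $J=\pi^{-1}((z-r,z+r))$, and use lemma \ref{good}(a) to find $p$ and $p'$. Hence $r_n\to0$.

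Let $0=t_1<t_2<\dots$ be the times at which $s^{-j}\delta_j$ is strictly smaller than ever before. Since $r_n\to0$, there are infinitely many of them and $\delta_{t_k}\to0$. Let $e_k\in C$ be nearest to $T^{t_k}x$. For $t_k\le j<t_{k+1}$, the interval between $T^jx$ and $T^{j-t_k}e_k$ has length $s^{j-t_k}\delta_{t_k}\le\delta_j$, so its interior misses $C$. During this time, $x$ therefore copies an initial block of a basic sequence.

Suppose $t_{k+1}-t_k=m$ for infinitely many $k$. For these $k$ we have $|T^me_k-e_{k+1}|\to0$. As $C$ is finite, eventually $T^me_k=e_{k+1}$. Then $\delta_{t_{k+1}}=s^m\delta_{t_k}$, against the definition of $t_{k+1}$. This proves the claim.

Now fix $M$ and $s_0>1$, and consider only slopes $s\geq s_0$. Fix also the orientations of the intervals of the partition, the eventually periodic basic sequences, and prefixes of the other ones after which all blocks are longer than $M$. There are countably many such choices. Every remaining symbol is a copy of a symbol in an earlier position. So the first $n$ symbols of all basic sequences are determined by the starting positions of the blocks and the names of the sequences they copy. This leaves at most
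$$\Bigg(\sum_{k\le n/M+1}\binom nk(2d)^k\Bigg)^{2d}=O(e^{\epsilon_Mn})$$
possibilities, where $\epsilon_M\to0$ as $M\to\infty$.

These symbols determine the first $n$ coefficients of the kneading determinant $D(t)$ of $T$. By \cite{MTh}, $D(1/s)=0$, $D(0)=1$, and the determinants are uniformly bounded on compact subsets of the unit disk. Two of them with the same first $n$ coefficients differ by $O(\theta^n)$ on $|t|\le1/s_0$, for some $\theta<1$. By Jensen's formula they have at most $k_0$ zeros in a slightly larger disk. Dividing by these zeros leaves a function which is bounded below on $|t|\leq 1/s_0$. So each possibility confines $1/s$ to $k_0$ intervals of length $O(\theta^{n/k_0})$. The numbers $\theta$ and $k_0$ do not depend on $M$. The slopes in question thus form a set of dimension at most $k_0\epsilon_M/|\log\theta|$. Let $M\to\infty$, and then $s_0\to1$.
\end{proof}

\section{The puzzle at a conical critical point}

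In sections 3, 4 and 5 we fix a map $f\in P$ of positive entropy and a conical critical point $c$ of $f$.

\subsection{The base piece}

Let $A$ be the union of the orbits of $p$ and $p'$. Replacing $(p,p')$ by a component of $(p,p')\setminus A$, we may assume that this interval misses $A$. Take $A'$ and $\Lambda$ from lemma \ref{good}.

The Julia sets of maps $g\in P$ are connected. Let $G_g$ be the Green function, and let $\varphi_{g,g'}$ be the real-symmetric B\"ottcher conjugacy between the basins of infinity of $g$ and $g'$ which is increasing near infinity on $\R$. The external rays landing on $A$ form a finite, symmetric, forward invariant family. They cut $\{G_f<1\}$ into Jordan domains. These domains and the components of their preimages are the \emph{puzzle pieces}. Two pieces are nested or disjoint, and a bounded Fatou component which meets a piece lies inside it. Let $W$ be the piece of depth zero containing $(p,p')$, so that $\overline W\cap\R=[p,p']$.

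The rays, $\partial W$ and $\Lambda$ move holomorphically over a complex neighborhood of $f$. We write $W_g$, $A_g$, $A'_g$ and $\Lambda_g$ for the continuations. Call the points of $\Lambda_g\cap W_g$ \emph{walls}, and the intervals into which they cut $W_g\cap\R$ \emph{cells}.

Fix a compact ball $B\subset P$ centered at $f$, as small as we like, with the following properties.

\begin{itemize}
\item[(B1)] No other map in $B$ is affinely conjugate to $f$, and $g(c)\notin\partial I$ for $g\in B$.
\item[(B2)] For $g,g'\in B$, the map $\varphi_{g,g'}$ extends from $\partial W_g$ to a real-symmetric $K_0$-quasiconformal map $W_g\to W_{g'}$ which respects the walls. All cells have hyperbolic diameter at most $M_0$ in $W_g$. Here $K_0$ and $M_0$ are constants.
\item[(B3)] The points of $A'_g$ are two-sided for $g\in B$.
\item[(B4)] For each pinned critical point $c_i$ of $f$, choose $j_i$ such that $f^{j_i}(c_i)$ is two-sided in a repeller $\Lambda_i$. Then $\Lambda_i$ persists over $B$, and $g^j(c_i)\neq c$ for $j\le j_i$ and $g\in B$.
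\end{itemize}

Property (B1) can be arranged because only finitely many maps in $P$ are affinely conjugate to $f$. The extension in (B2) comes from the $\lambda$-lemma. The bound on the cells follows from lemma \ref{good}(c), since near $p$ and $p'$ the piece $W$ is a conformal copy of a sector invariant under the dynamics at a repelling cycle. For (B4), note that $c$ is not on a finite orbit.

We also need a supply of points which escape without coming near $c$. Let $D$ be a union of closed disks around the points of $A$, so small that for $g$ near $f$ only the orbits in $A_g$ stay in $D$ forever. Choose $\eta>0$ so that the parts of our rays of potential at most $d\eta$ lie in the interior of $D$. Define
$$\N_g=\{z:\ \text{the orbit of $z$ stays in $D$ until it enters }\{G_g\geq\eta\}\}.$$
This set is forward invariant, and it is a neighborhood of $\partial W_g\setminus A_g$. It is also invariant under the local inverse branches along $A_g$. By compactness of a fundamental domain in each of the two corner sectors, there is $R$ such that, for $g$ near $f$,
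\begin{equation}\label{net}
W_g\setminus\N_g\ \text{ lies within hyperbolic distance $R$ of the geodesic }W_g\cap\R .
\end{equation}

\subsection{The landing domains}

Let $n_1<n_2<\dots$ be times as in the definition of a conical point. Let $V_a(g)$ be the component of $g^{-n_a}(W_g)$ containing $c$; it is defined for $g$ near $f$. All critical values of the iterates of $f$ are real. So the relevant inverse branch of $f^{n_a-1}$ is univalent on $\C\setminus(\R\setminus J)$, a domain which contains $\overline W$ and meets the Julia set. The limits of these branches are constant, hence $V_a(f)$ shrinks to $c$. We may therefore assume that $V_a(f)$ lies in a small disk around $c$, and that $g^{n_a}:V_a(g)\to W_g$ has degree two for $g$ near $f$.

Each point $f^j(c)$ lies outside $\Lambda$, has potential zero and eventually leaves $D$. So it has a neighborhood which misses $\N_g\cup\Lambda_g$ for all $g$ near $f$. Passing to a subsequence of the $n_a$, we get, for $g$ near $f$ (depending on $a$),
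\begin{equation}\label{sparse}
g^j(V_{a+1}(g))\cap(\N_g\cup\Lambda_g)=\emptyset\qquad\text{for }0\le j\le n_a .
\end{equation}

Let $X_a(g)$ be the set of points whose orbits meet $V_a(g)$. Its components are puzzle pieces, which we call \emph{landing domains}. A landing domain $U$ is carried through distinct landing domains onto $V_a(g)$, and then by $g^{n_a}$ onto $W_g$. Each critical point is met at most once on the way, so the resulting proper map
$$F_U:U\to W_g$$
has degree at most $2^{d-1}$. If $U$ meets $\R$, its \emph{walls} are the real preimages under $F_U$ of the walls of $W_g$, and they cut $U\cap\R$ into \emph{cells}.

Recall a standard property of proper maps of bounded degree between disks: the components of the preimage of a hyperbolic ball of bounded radius have bounded hyperbolic diameter. In particular, the cells of all landing domains have uniformly bounded hyperbolic diameter.

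\begin{lemma}\label{area}
There are $C_0>0$ and $\theta<1$ such that, for each $a$ and all $g\in P$ close enough to $f$, the area of $X_a(g)$ is at most $C_0\theta^a$, and each landing domain meets $\R$ in an interval of length at most $C_0\theta^a$.
\end{lemma}

\begin{proof}
Let $U$ be a component of $X_a(g)$. By (\ref{sparse}) and the forward invariance of $\N_g\cup\Lambda_g$, the set $F_U^{-1}(\N_g\cup\Lambda_g)$ is disjoint from $X_{a+1}(g)$.

By (\ref{net}), every point of $W_g$ is at bounded hyperbolic distance from a unit hyperbolic ball contained in $\N_g$. By the property just recalled and the Schwarz Lemma, the same is true of $U$ and $F_U^{-1}(\N_g)$. The Koebe theorem and the Vitali covering lemma now show that $F_U^{-1}(\N_g)$ occupies a definite proportion of the area of $U$. Summing over $U$ gives
$$\operatorname{area}X_{a+1}(g)\le\theta\operatorname{area}X_a(g).$$

A component of $X_{a+1}(g)$ inside $U$ contains no wall of $U$, so its real trace lies in a cell. This cell has bounded hyperbolic diameter in $U$, hence also in the larger domain $\C\setminus(\R\setminus U)$. So its length is at most $\theta|U\cap\R|$. In both estimates $\theta<1$ is independent of $a$.
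\end{proof}

\section{The bones through a nearby map}

\subsection{Definitions and first goals}

Fix $a$ so large that, by lemma \ref{area}, no landing domain of a map near $f$ contains two critical points. We drop the index $a$ from $V_a$ and $X_a$. The two walls adjacent to $f^{n_a}(c)$ map into $A'$ within some number $m$ of steps; put $N=n_a+m$.

Let $g$ be a generic map close to $f$. We ask that lemma \ref{area} applies to $g$, that $g^j(c)\notin A'_g$ for $j\le N$, and that $g^{n_a}(c)$ lies in the continuation of the cell of $f^{n_a}(c)$. Call a critical point \emph{near} if its $g$-orbit meets $V(g)$, and \emph{remote} otherwise. The point $c$ is near.

Consider a cycle of $g$ which attracts $k\geq1$ remote critical points. The quotient of its punctured linearizing neighborhood by the dynamics is a torus, on which these orbits give $k$ distinct marked points. We require that the multiplier of the cycle, and the $k-1$ ratios of linearizing coordinates of these orbits, keep the values they have at $g$. Taken over all such cycles, these are the \emph{remote equations}. They are real analytic, and there is one for each remote critical point.

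\begin{defn}
A path $g_t$ in $B$ starting at $g$ is \emph{admissible} if for every $t$:
\begin{itemize}
\item[(A1)] the remote critical points are attracted to the continuations of their cycles, and the remote equations hold;
\item[(A2)] each critical point other than $c$ either is attracted to an attracting cycle or eventually maps to $c$;
\item[(A3)] $g_t^j(c)\notin A'_{g_t}$ for $0\le j\le N$.
\end{itemize}
\end{defn}

Our goal is to continue an admissible path until (A3) fails, with control on the entropy. We first note what such a path preserves.

\begin{lemma}\label{isotopy}
Along an admissible path:

(a) The puzzle of depth at most $N$, the landing domains and their cells move continuously, and each keeps its critical points. The orbit of a remote critical point stays outside $X(g_t)$ and meets no further critical point.

(b) No critical value lies in $\partial I$, and no cycle in $\partial I$ is parabolic.
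\end{lemma}

\begin{proof}
(a) By (A2), a critical orbit which enters a repeller has passed through $c$ before. So by (A3) no critical point maps into $A'_{g_t}$ within $N$ steps. This proves the statement about depth at most $N$. It also shows that $g_t^{n_a}(c)$ stays in its cell.

A boundary point of a landing domain either escapes or maps into $A_{g_t}$, and its orbit never enters $V(g_t)$. By (A2) it is not critical. If a critical point were a wall of a landing domain, its orbit would pass through $c$, necessarily at the landing time; then $g_t^{n_a}(c)$ would be a wall. Induction on the landing time now proves the statement about landing domains and cells.

In particular, remote orbits stay outside $X(g_t)$, so they avoid the near critical points. They avoid each other, and are infinite, by the remote equations.

(b) Remote orbits are infinite, and $c$ is covered by (B1). The orbit of any other near critical value meets $V(g_t)$, whose closure misses the invariant set $\partial I$. Finally, the immediate basin of a parabolic cycle contains a critical point, so by (A2) it contains $c$. One of its components then lies in $V(g_t)$, and the cycle cannot be in $\partial I$.
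\end{proof}

By (b), an admissible path can reach the boundary of $B$ only on its bounding sphere.

Say that a map is \emph{linked} if every near critical point is sent to a critical point by some positive iterate.

\begin{lemma}\label{start}
There is an admissible path of constant entropy from $g$ either to a linked map or to the bounding sphere of $B$.
\end{lemma}

\begin{proof}
A real hyperbolic component is parametrized homeomorphically by the real Blaschke models of the maps between its critical Fatou components (\cite{Mi}; see also \cite[section 3]{BvS}). The components outside $X(g)$ form a forward invariant family, and we leave the model unchanged on them.

Each critical component inside $X(g)$ has degree two. On a periodic one the model is $\pm z(z-u)/(1-uz)$, and we let $u$ go to $0$. On a strictly preperiodic one, we slide the critical value along the real diameter of the next critical component until it reaches a critical point. We stop if the resulting path reaches the sphere. It consists of hyperbolic maps, so it is admissible and has constant entropy.
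\end{proof}

Suppose an admissible path has led to a linked map $g_0$ in the interior of $B$. For each near critical point $c_i\neq c$, let
$$g_0^{m_i}(c_i)=c_{k(i)}$$
be its first arrival at a critical point. Call this relation, and also the orbit segment it describes, a \emph{link}.

\begin{defn}
Consider the maps in the interior of $B$ which satisfy (A1), (A3) and all these links, and for which no link meets a critical point between its ends. The \emph{bone} $\Gamma$ through $g_0$ is the path component of $g_0$ in this set.
\end{defn}

Following the links from any critical point, we arrive at $c$, at a remote critical point or at a superattracting cycle. So (A2) holds on $\Gamma$, and paths in $\Gamma$ continue our path admissibly. We stop every itinerary at its first critical symbol. With this convention, the itineraries of all critical values except that of $c$ are constant on $\Gamma$.

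\subsection{Smoothness and the impossibility of loops}

\begin{lemma}\label{smooth}
$\Gamma$ is a smooth analytic curve. If at some point of $\Gamma$ the orbit of $c$ first arrives at a critical point $c_k$ at time $n$, then the function $\tilde g\mapsto\tilde g^n(c)-c_k$ on $\Gamma$ has a simple zero there.
\end{lemma}

\begin{proof}
First-arrival relations which start at distinct critical points have linearly independent differentials in the space of polynomials. This is the transversality of critical relations; see \cite{LSvS}. Quasiconformal deformations supported in the basins of the remote cycles preserve all such relations. They also realize every infinitesimal change of the marked quotient tori. So we may add the remote equations without losing independence. By lemma \ref{isotopy}(b) the cycles in $\partial I$ persist, so the normalization of $P$ is a local slice for affine conjugacy and independence holds in $P$. The bone is defined by $d-2$ of these equations, and $\dim P=d-1$.
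\end{proof}

\begin{lemma}\label{unique}
If at two points of $\Gamma$ the orbit of $c$ arrives at a critical point with the same itinerary, then the two points coincide.
\end{lemma}

\begin{proof}
Both maps are hyperbolic. Their critical orbits are ordered in the same way. Indeed, remote orbits do not collide along $\Gamma$, and every other comparison involves a point which arrives at a critical point, so it is decided by itineraries.

Choose a real-symmetric quasiconformal map which fixes $\pm1$, matches the critical orbits, and is a conformal conjugacy near infinity and near all attracting cycles. At the remote cycles this is possible because of the remote equations; the other attracting cycles are superattracting. Its successive lifts have the same dilatation. They converge to a quasiconformal conjugacy which is conformal on the Fatou set. The Julia set has zero area, so the conjugacy is the identity.
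\end{proof}

\begin{corol}
$\Gamma$ is an open arc.
\end{corol}

\begin{proof}
Since $g_0$ is linked, there is a least $n\geq1$ for which the $n$-th image of $c$ is a critical point $c_k$ somewhere on $\Gamma$. The earlier symbols of its itinerary are constant on $\Gamma$. If $\Gamma$ were a circle, the simple zero given by lemma \ref{smooth} would force a second zero, against lemma \ref{unique}.
\end{proof}

\subsection{The entropy along a bone}

\begin{lemma}\label{mono}
Of the two halves into which $g_0$ divides $\Gamma$, there is one on which $h\geq h(g_0)$, and there is one on which $h\le h(g_0)$.
\end{lemma}

\begin{proof}
Let $w$ be a finite word in the laps which is not a power and which contains an odd number of decreasing laps. Let $E_w\subset\Gamma$ be the set of maps having a periodic orbit which avoids the critical points and has itinerary $w^\infty$. This set is open, because a fixed point of a decreasing branch is simple.

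\emph{Claim: $E_w$ has at most one boundary point in $\Gamma$.}

At a boundary point, the orbits converge to a cycle through a critical point. This cycle is superattracting, so they are its continuations and its period is $|w|$. It contains $c$, since a cycle made of links stays superattracting along $\Gamma$.

Say $c$ is a local maximum. Among the positions of $w$ whose laps are adjacent to $c$, take the one followed by the largest itinerary. On $E_w$, the image of the point in this position is the largest of the corresponding images. So in the limit $c$ occupies this position, which depends only on $w$.

Now compare two boundary points, going backwards around the cycle from $c$. Suppose that at the first one a link starts at some position, with a critical point $c_i$, and ends at a position where both cycles have the same critical point. At the second boundary point, the image of $c_i$ and the corresponding point of the cycle travel through the same closed laps to the same point, so they are equal. Hence $c_i$ occupies the same position there too. By induction and symmetry, the critical positions of the two cycles agree. So $c$ has the same itinerary at both points, and lemma \ref{unique} proves the claim.

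Let $g_-$ and $g_+$ lie on different halves. If both have entropy smaller than $h(g_0)$, then (F4) gives a word $w$ with $g_0\in E_w$ and $g_\pm\notin E_w$. This contradicts the claim.

Suppose that both have entropy larger than $h(g_0)$. Their kneading-data differ only in the itinerary of the value of $c$. Still assuming that $c$ is a maximum, name them so that this itinerary is at least as large at $g_+$ as at $g_-$. A word $w_0\dots w_n$ in the open laps is realized by a point exactly when the cylinder of $w_1\dots w_n$ is nonempty and meets the image of the lap $w_0$. The second condition is decided by comparing $w_1\dots w_n$ with the itineraries of the ends of that image. By induction on $n$, every finite word realized by $g_-$ is realized by $g_+$.

By (F4) there are infinitely many $w$ with $g_-\in E_w$ and $g_0\notin E_w$. For each of them, the closed $g_+$-cylinders of the powers of $w$ intersect in a compact interval, possibly a point, which $g_+^{|w|}$ maps into itself. Consider a fixed point in it. Either it shows that $g_+\in E_w$, or it lies on a superattracting cycle and $w^\infty$ is one of its two one-sided itineraries. The latter happens for finitely many $w$. Likewise $g_0\in\partial E_w$ for finitely many $w$. For any other $w$, the set $E_w$ has a boundary point on each half, which contradicts the claim.
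\end{proof}

\subsection{The ends of a bone}

\begin{lemma}\label{ends}
Each end of $\Gamma$ converges to a map $g_*\in B$ which satisfies (A1) and (A2). If $g_*$ satisfies (A3) and is not on the bounding sphere, then it is linked, and the total length of its links is smaller than at $g_0$.
\end{lemma}

\begin{proof}
Consider a remote cycle. Its immediate basin lies outside $X$, so it contains only remote critical points. Normalize the linearizing coordinate by one remote orbit. By the remote equations, the maximal disk on which its inverse is univalent is the same all along $\Gamma$. Fixed iterates of the remote critical points are images of fixed points of this disk. These univalent maps are uniformly bounded. They do not degenerate, because the multiplier is fixed and nonzero. So (A1) holds at every limit point of $\Gamma$. The links, and hence (A2), also pass to the limit.

Near a limit point, $\Gamma$ is therefore a union of branches of a one-dimensional semianalytic set. So each end converges.

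Suppose $g_*$ satisfies (A3) and is not on the sphere. For maps on $\Gamma$, let $\delta>0$ be the least distance from an intermediate point of a link to the critical set. Since $g_*\notin\Gamma$, we have $\delta\to0$ at this end. Along a sequence, $\delta$ is realized by a fixed link point $y$ and a fixed critical point $c_k$. By lemma \ref{isotopy}, $c_k$ is not remote.

Suppose $c_k\ne c$. The images of $y$ and $c_k$ are then distinct points of links, at distance $O(\delta^2)$. Iterate both. As long as both are intermediate points, they are at distance at least $\delta$ from the crit set, so they lie in the same lap. They thus stay distinct and at distance $O(\delta^2)$. After a bounded number of steps one of them reaches the end of its link. The other one is then an intermediate point within $O(\delta^2)$ of a critical point, a contradiction.

So at $g_*$ a link passes through $c$. Hence $c$ arrives at a critical point, and $g_*$ is linked. No first arrival has become later, and at least one has become earlier.
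\end{proof}

Start with the path of lemma \ref{start}. Continue along the half-bones chosen by lemma \ref{mono}, changing bones as in lemma \ref{ends}. The total length of the links can decrease only finitely often, so we obtain:

\begin{prop}\label{path}
For either sign, there is a path in $B$ from $g$ along which $\pm(h-h(g))\geq0$ and (A2) holds, and which is of one of the following two kinds: it is admissible and ends on the bounding sphere of $B$, or it ends at a map for which (A3) fails.
\end{prop}

\section{The quasiconformal construction}

We now rule out paths of the first kind. Let an admissible path lead from $g$ to $g'$. Write $\varphi=\varphi_{g,g'}$, and write $U'$ for the continuation of a piece $U$.

\subsection{The critical landing domains}

The device of moving a critical value before lifting is borrowed from \cite{AKLS}. Here the cells provide the necessary bound.

\begin{lemma}\label{lift}
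There is $K$, independent of $a$, $g$ and the path, with the following property. For each landing domain $U$ containing a critical point, $\varphi$ extends from $\partial U$ to a $K$-quasiconformal map $\Theta_U:U\to U'$.
\end{lemma}

\begin{proof}
Consider the chain $U=U_0\to U_1\to\dots\to U_r=W_g$. All its pieces are symmetric. At most $d-1$ of its steps have degree two, and the others are conformal. Pull back the walls to every $U_j$. The cells have uniformly bounded hyperbolic diameter. By lemma \ref{isotopy} they correspond to the cells of $U_j'$, and corresponding critical values lie in corresponding cells.

Going backwards from (B2), we construct real-symmetric quasiconformal extensions $\Theta_j:U_j\to U_j'$ of $\varphi$ which send each cell to within bounded hyperbolic distance of the corresponding cell. At a conformal step we simply lift, and no constant changes.

At a step of degree two, let $v\in U_{j+1}$ and $v'\in U_{j+1}'$ be the critical values. The points $\Theta_{j+1}(v)$ and $v'$ are at bounded distance. So there is a symmetric self-map of $U_{j+1}'$ which sends the first to the second, is the identity on the boundary, has bounded dilatation, and moves all points by a bounded distance. Compose $\Theta_{j+1}$ with it, and let $\Theta_j$ be the lift which is increasing on $\R$. On $\partial U_j$, the maps $\Theta_j$ and $\varphi$ lift the same map and agree at the real points, so they are equal.

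In suitable disk coordinates the step is $z\mapsto\pm z^2$. The cell of the critical point is sent to within bounded distance of the critical point. Any other cell is sent to the same side of the critical point as its corresponding cell, and the images of the two under $z^2$ are at bounded distance. So they are themselves at bounded distance. The constants change at most $d-1$ times.
\end{proof}

\subsection{Admissible paths stay in the ball}

\begin{prop}\label{short}
If $a$ is large enough, and $g$ is then close enough to $f$, no admissible path from $g$ reaches the bounding sphere of $B$.
\end{prop}

\begin{proof}
We spread the maps $\Theta_U$ over the plane by the usual pullback argument (compare the Spreading Principle in \cite{KSvS}). Consider the following configuration:
\begin{itemize}
\item the finitely many critical landing domains $U$;
\item the forward images of their boundaries, together with $\{G_g\geq1\}$;
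\item small linearizing disks around the remote cycles, together with the remote orbits.
\end{itemize}
The last two items lie outside $X(g)$ and are forward invariant. By lemma \ref{isotopy}, the path moves this configuration by an isotopy. It is bounded by finitely many quasi-arcs and points. So in the class of this isotopy there is a quasiconformal map $\Psi_0$ of the plane which equals $\Theta_U$ on the first item and $\varphi$ on the second. By (A1) we can also make it a conformal conjugacy on the linearizing disks which matches the remote orbits.

Define $\Psi_{n+1}$ as $\Theta_U$ on each critical landing domain, and elsewhere as the lift satisfying
$$g'\circ\Psi_{n+1}=\Psi_n\circ g .$$
The only critical points involved in this lift are remote, and their values are matched. Lifting the isotopy shows that $\Psi_{n+1}$ exists and agrees with $\Psi_0$ on the configuration. The dilatation does not increase, so a subsequence converges to a quasiconformal map $\Psi$.

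On each landing domain, $\Psi$ is a conformal pullback of some $\Theta_U$. Consider a point of the Fatou set outside $X(g)$. It either escapes, or converges to an attracting cycle whose immediate basin lies outside $X(g)$. That immediate basin contains a critical point, so the cycle is remote. Hence $\Psi$ is conformal at almost every such point. The Julia set of the hyperbolic map $g$ has zero area. So $\Psi$ is $K$-quasiconformal, and its Beltrami coefficient vanishes almost everywhere outside $X(g)$.

Suppose the proposition is false. Then we can let $a\to\infty$ and $g\to f$ in such a way that $g'$ converges to a map $f'$ on the sphere. Near infinity the maps $\Psi$ converge to $\varphi_{f,f'}$, so a subsequence converges on the whole plane to a $K$-quasiconformal map. By lemma \ref{area} the Beltrami coefficients tend to zero in measure. So the limit is affine. It conjugates $f$ to $f'$ near infinity, hence everywhere, and this contradicts (B1).
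\end{proof}

\subsection{The big picture}

The last three sections can be summarized as follows.

\begin{thm}\label{push}
Let $f\in P$ with $h(f)\notin\E$, let $\epsilon>0$, and choose a sign. Let $g_k\to f$ be generic maps. For large $k$ there is a path from $g_k$, within distance $\epsilon$ of $f$, along which $\pm(h-h(g_k))\geq0$. Moreover, every limit point $f'$ of the endpoints of these paths has $\sigma(f')>\sigma(f)$.
\end{thm}

\begin{proof}
By the definition of $\E$, the map $f$ has a conical critical point $c$. Take $B$ of radius less than $\epsilon$, and fix $a$ as in proposition \ref{short}; this fixes $N$. For large $k$, the path of proposition \ref{path} is of the second kind. So $f'^j(c)\in A'_{f'}$ for some $j\le N$. By (B3), $c$ is pinned for $f'$. It is not pinned for $f$, where its orbit is infinite.

It remains to show that a critical point $c_i$ pinned for $f$ is also pinned for $f'$. Put $x=f^{j_i}(c_i)$. By (A2) and (B4), along our paths the $j_i$-th image of $c_i$ never lies in the continuation of $\Lambda_i$. Take any $y<x<y'$ in $\Lambda_i$. For large $k$ this image starts between the continuations of $y$ and $y'$, so it stays between them. Let $k\to\infty$, and then let $y$ and $y'$ tend to $x$. We find that $f'^{j_i}(c_i)$ is the continuation of $x$, which is two-sided.
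\end{proof}

\section{Topological conclusions}

Fix $h_0\in[0,\log d]\setminus\E$.

\subsection{The two sides of an isentrope}

\begin{lemma}\label{sides}
Every point of $i(h_0)$ lies in the closure of $\{h>h_0\}$ and in the closure of $\{h<h_0\}$.
\end{lemma}

\begin{proof}
Suppose $h\le h_0$ on an open set $O\subset P$ which meets $i(h_0)$. Choose $f\in O\cap i(h_0)$ with $\sigma(f)$ maximal. Apply theorem \ref{push}, with the sign $+$ and a small $\epsilon$, to any generic sequence $g_k\to f$. The endpoints have entropy between $h(g_k)$ and $h_0$. So $f'\in O\cap i(h_0)$, against the choice of $f$. The other side is treated in the same way.
\end{proof}

\begin{lemma}\label{finite}
Let $B_1\subset P$ be a compact ball, and let $B_2$ be a smaller concentric ball. Only finitely many components of $B_1\setminus i(h_0)$ meet $B_2$.
\end{lemma}

\begin{proof}
Suppose that infinitely many distinct components $O_k$ meet $B_2$. We may assume that $h-h_0$ has the same sign on all of them. By uniform continuity, a component on which $|h-h_0|$ reaches a given positive value has a definite volume. Hence
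$$\sup_{O_k}|h-h_0|\to0 .$$
Let $Y$ be the set of subsequential limits of points $g_k\in O_k$ which do not lie on the bounding sphere of $B_1$. It is a nonempty subset of $i(h_0)$. Choose $f\in Y$ with $\sigma(f)$ maximal. The sets $O_k$ are open in $B_1$, so along a subsequence there are generic maps $g_k\in O_k$ converging to $f$.

Apply theorem \ref{push} with the sign of $h-h_0$ on the $O_k$, and with $\epsilon$ smaller than the distance from $f$ to the bounding sphere of $B_1$. The paths lie in $B_1$ and avoid $i(h_0)$, so they stay in the $O_k$. Thus $f'\in Y$ and $\sigma(f')>\sigma(f)$, a contradiction.
\end{proof}

\subsection{Local connectivity}

\begin{thm}\label{main}
$i(h_0)$ is locally connected and arcwise connected.
\end{thm}

\begin{proof}
Let $f\in i(h_0)$, and let $B_2\subset B_1$ be small balls centered at $f$ as above. By lemmas \ref{sides} and \ref{finite}, a neighborhood of $f$ in $i(h_0)$ is covered by finitely many sets $\overline{O^+}\cap\overline{O^-}$. Here $O^+$ and $O^-$ are components of $B_1\setminus i(h_0)$ on which $h>h_0$ and $h<h_0$, respectively.

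Each of these sets lies in a single component of $i(h_0)\cap B_1$. To see this, let $\Omega$ be the component of $B_1\setminus\overline{O^+}$ which contains $O^-$. The closed connected sets $\overline\Omega$ and $B_1\setminus\Omega$ cover $B_1$. A compact convex set is unicoherent, so their intersection $\partial\Omega$ is connected. Moreover, with boundaries taken in $B_1$,
$$\overline{O^+}\cap\overline{O^-}\subset\partial\Omega\subset\partial O^+\subset i(h_0).$$

So a neighborhood of $f$ meets only finitely many components of $i(h_0)\cap B_1$. They are closed, hence the one containing $f$ is a neighborhood of $f$ in $i(h_0)$. Thus every point of $i(h_0)$ has arbitrarily small connected neighborhoods, and $i(h_0)$ is locally connected. It is also locally compact, and connected by (F3). A metric space with these three properties is arcwise connected.
\end{proof}

\begin{corol}\label{arc}
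If $d=3$, then $i(h_0)$ is a simple arc.
\end{corol}

\begin{proof}
Here $P$ is a triangle with one side removed. The entropy tends to $0$ at that side, where the maps become monotone. So $i(h_0)$ is a locally connected continuum, and it is not a point since it separates $P$.

The two sides $\{h>h_0\}$ and $\{h<h_0\}$ are connected. Indeed, take a path from a map of entropy $0$ to the map of entropy $\log d$. A final portion of it lies in $\{h>h_0\}$ and meets every isentrope of that set, so (F3) applies. An initial portion does the same for $\{h<h_0\}$.

Lemmas \ref{sides} and \ref{finite}, applied to a shrinking sequence of balls, show that each point of $i(h_0)$ is the end of a path in either side. So $i(h_0)$ contains no triod: joining its three tips through each of the two sides would embed the graph $K_{3,3}$ in the plane. It contains no circle either. A circle would enclose a whole side, but one side contains a corner of $P$ and the other accumulates on the removed side. A nondegenerate locally connected continuum with no triod and no circle is an arc.
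\end{proof}

Theorem \ref{dim}, lemma \ref{sides}, theorem \ref{main} and corollary \ref{arc} together give the Main Theorem.

\end{document}
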